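\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\EE}{{\cal E}}
\newcommand{\CC}{{\cal C}}
\newcommand{\MM}{{\cal M}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BN}{{\mathbb N}}
\newcommand{\BX}{{\mathbb X}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{On a criterion for uniqueness of renormalized solutions to equations with general measure data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study renormalized solutions to $-Au=\mu$, where $A$ corresponds to a transient regular symmetric Dirichlet form and $\mu$ is a bounded Borel measure. If $A$ has a Green function, uniqueness is governed by the proportionality of excessive functions with a common pole, and no Feller property is needed. If $A$ is Feller, uniqueness holds in $L^1_{loc}$, and no Green function is needed. The Feller property and a Green function together do not give unrestricted uniqueness, whereas finely continuous test functions give it for every form. We also show that the renormalized solutions of Dal Maso, Murat, Orsina and Prignet for nonlinear monotone operators need not be unique.
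\end{abstract}

\section{Introduction}

Let $E$ be a locally compact separable metric space carrying a Radon measure $m$ of full support, and let $A$ be the operator of a regular transient symmetric Dirichlet form $(\EE,D(\EE))$ on $L^2(E;m)$. We are concerned with uniqueness for the equation
\begin{equation}\label{eq}
-Au=\mu,
\end{equation}
where $\mu$ is a bounded Borel measure with smooth part $\mu_d$ and concentrated part $\mu_c$. Klimsiak \cite{K} calls a Borel function $u$ a \emph{renormalized solution} to (\ref{eq}) if
\begin{enumerate}
\item[(i)] for each $k>0$ the function $T_k(u)=(u\wedge k)\vee(-k)$ belongs to the extended Dirichlet space $D_e(\EE)$,
\item[(ii)] there are bounded smooth measures $\nu_k$ such that for all bounded $\eta\in D_e(\EE)$,
\[
\EE(T_k(u),\eta)=\langle\mu_d+\nu_k,\eta\rangle,
\]
\item[(iii)] $\nu_k\to\mu_c$ narrowly, that is, against all $\eta\in C_b(E)$, as $k\to\infty$.
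\end{enumerate}
Earlier versions of this definition require convergence in variation, for smooth $\mu$ \cite{KR1}, or convergence of Green potentials \cite{KR2}.

Let $(R_\alpha)$ be the resolvent of a Hunt process associated with $\EE$. Throughout \cite{K} it is assumed that
\begin{enumerate}
\item[(G)] $R_1(x,\cdot)\ll m$ for every $x\in E$,
\end{enumerate}
so that $A$ has a Green function $G$. By \cite[Theorem 4.9]{K}, the potential $R\mu=\int G(\cdot,y)\,\mu(dy)$ is then a renormalized solution. It is the only one if the resolvent is strong Feller, and the only one in $L^1(E;m)$ if $R_\alpha(C_b(E))\subset C_b(E)$. The later paper \cite{KR3} describes further properties of $R\mu$, again under (G). We know of no stronger uniqueness theorem for (i)--(iii). The natural question is whether the additional hypotheses can be removed and, if not, what should replace them.

Our main result answers this question under (G). An excessive function is said to have a pole at $x$ if it coincides with its reduced function on every neighbourhood of $x$. Its mass is defined in Section \ref{sec4}; the mass of $R\gamma$ is $\gamma(E)$. Consider the condition
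\begin{enumerate}
\item[(P)] for every $x\in E$, each excessive function of finite mass with a pole at $x$ is a multiple of $G(\cdot,x)$.
\end{enumerate}
This is a form of the proportionality axiom of axiomatic potential theory (see \cite{Herve}). In Theorem \ref{main} we prove that (P) implies uniqueness for every $\mu$, with no continuity or integrability assumption. If truncation at bounded excessive functions is allowed in (i)--(iii), then (P) is also necessary. For constant truncation levels it is necessary whenever $A$ admits cut-off functions, and Example \ref{ex3} shows that this proviso cannot be omitted.

Our second result (Theorem \ref{feller}) dispenses with the Green function. It assumes only that
\begin{enumerate}
\item[(F)] $R_\alpha f$ is continuous for all $f\in C_c(E)$ and $\alpha>0$,
\end{enumerate}
and gives uniqueness in $L^1_{loc}(E;m)$, together with a necessary and sufficient condition for existence. The two theorems contain the two cases of \cite[Theorem 4.9]{K}.

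Neither theorem extends to unconditional uniqueness. Under (G) alone, uniqueness can fail in $\bigcap_{p<\infty}L^p$, and under (F) alone it can fail in weak $L^1$ (Example \ref{ex1}). It can fail even if (G) holds and $R_\alpha(C_b(E))\subset C_b(E)$ (Example \ref{ex2}). These are the hypotheses listed in the introduction of \cite{K}. Thus the integrability assumption in the theorem proved there can be localized, but not deleted.

The obstruction lies in the topology used in (iii). If the test functions in (iii) are all bounded finely continuous functions, then uniqueness holds for every form, and a solution exists precisely when $\mu R_1\ll m$ (Theorem \ref{fine}). Moreover, $\nu_k^\pm\to\mu_c^\pm$ against these functions. This extends the narrow convergence obtained under (G) in \cite{K}. In place of the Tanaka--Meyer formula used there, we use Rost's embedding theorem.

Definition (i)--(iii) is modelled on that of Dal Maso, Murat, Orsina and Prignet \cite{DMOP} for Leray--Lions operators $-\mbox{div}\,a(x,\nabla u)$ with $p$-growth in $\BR^d$. For these operators uniqueness is known for comparable solutions \cite{DMOP,Guibe}, and the general case is recorded as open in \cite{Guibe,K}. In Section \ref{sec6} we give a counterexample for every $1<p<d$. For $p\ne2$ the operator satisfies even the strong monotonicity and continuity hypotheses of the partial uniqueness theorems. As in the linear examples, narrow convergence records the total flux entering a point but not the direction from which it comes. A related non-uniqueness of $p$-harmonic Green functions on metric spaces was found in \cite{BBEZ}. Our example does not settle the problem for the $p$-Laplacian itself.

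\section{Notation and basic assumptions}

\subsection{Dirichlet forms and measures}

We refer to \cite{CF,FOT} for the standard facts recalled in this section. We write $\langle\mu,\eta\rangle=\int\eta\,d\mu$, $(u,f)=\int uf\,dm$ and $\CC=C_c(E)\cap D(\EE)$. Elements of the Hilbert space $(D_e(\EE),\EE)$ are taken quasi-continuous. A bounded sequence in $D_e(\EE)$ which converges a.e. has its limit in $D_e(\EE)$ and converges to it weakly. Every element of $D_e(\EE)$ is the limit, in norm and q.e., of a sequence from $\CC$.

By $\MM_b$ we denote the space of bounded signed Borel measures on $E$, with the variation norm $\|\cdot\|$. Its smooth elements, i.e. those charging no set of zero capacity, form the subspace $\MM_{0,b}$. A narrowly convergent sequence in $\MM_b$ is bounded, and the sequence of its variations is tight \cite[Theorem 8.6.2]{Bog}.

\subsection{Processes and potentials}

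We fix a Hunt process $\BX=(X_t,P_x)$ associated with $\EE$, with lifetime $\zeta$ and resolvent $(R_\alpha)$, and put $R=R_0$. Conditions (G) and (F) are assumed only where stated.

Excessive functions are taken to be Borel. If $s\ge0$ and $\alpha R_\alpha s\le s$ a.e. for all $\alpha>0$, then $s$ has an excessive $m$-version. If $s$ is excessive and finite a.e., then it is finite q.e., and $s\cdot m$ is an excessive measure.

Let $C^f_b(E)$ be the algebra of bounded Borel finely continuous functions. It contains $C_b(E)$, the bounded excessive functions, and $R_\alpha f$ for bounded Borel $f$ and $\alpha>0$. We say that $\sigma_n\to\sigma$ \emph{finely} if $\langle\sigma_n,\eta\rangle\to\langle\sigma,\eta\rangle$ for all $\eta\in C^f_b(E)$.

We fix a Borel function $g\in L^1(E;m)$ such that
\[
0\le g\le1,\qquad g>0\ \mbox{ a.e.},\qquad Rg\le1\ \mbox{ on }E,
\]
and put $\|u\|_g=(|u|,g)$. By transience and the maximum principle one may take $g=f\sum_{n\ge1}2^{-n}n^{-1}\one_{\{Rf\le n\}}$ with integrable $0<f\le1$. If $f\ge0$ and $(f,Rf)<\infty$, then
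\begin{equation}\label{pot}
Rf\in D_e(\EE),\qquad \EE(Rf,\eta)=(f,\eta),\quad \eta\in D_e(\EE),
\end{equation}
and $Rf$ is quasi-continuous \cite[Theorems 1.5.4, 4.2.6]{FOT}.

The following theorem combines the uniqueness of charges with Rost's theorem \cite{Rost}; for right processes see \cite{Fitz,Getoor}.

\begin{theorem}\label{rost}
Consider a Borel right process whose potential kernel $R$ is proper, i.e. $Rf$ is bounded for some $f>0$. Let $\gamma$ be a finite positive measure.
\begin{enumerate}
\item[\rm(i)] The measure $\gamma R$ determines $\gamma$.
\item[\rm(ii)] Every excessive measure $\xi\le\gamma R$ has the form $\xi=\gamma'R$, where $\gamma'=P_\gamma(X_\tau\in\cdot\,,\tau<\zeta)$ for some randomized stopping time $\tau$.
\end{enumerate}
\end{theorem}

We call $\mu\in\MM_b$ \emph{admissible} if $\mu R_1\ll m$. Under (G) every $\mu\in\MM_b$ is admissible.

\begin{lemma}\label{adm}
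Elements of $\MM_{0,b}$ and fine limits of admissible measures are admissible. If $\mu$ is admissible, then $|\mu|R\ll m$.
\end{lemma}
\begin{proof}
Let $m(B)=0$ and $h=R_1\one_B$. Then $h\in C_b^f(E)$ and $h=0$ a.e., hence q.e. This gives the first assertion. If $\mu$ is admissible, then $\mu R_\alpha\ll m$ for all $\alpha>0$ by the resolvent equation. Therefore
\[
\langle\mu,\eta h\rangle=\lim_{\alpha\to\infty}\langle\mu,\alpha R_\alpha(\eta h)\rangle=0,\quad\eta\in C_b(E).
\]
Thus $h\cdot\mu=0$. Hence $|\mu|R_1(B)=0$, and so $|\mu|R(B)=0$.
\end{proof}

In particular, $m$ and all admissible measures are carried by the absorbing set $\{R\one_{\{g=0\}}=0\}$, on which $R$ is proper. So Theorem \ref{rost} applies to $\BX$ and any admissible $\gamma\ge0$.

For admissible $\mu\ge0$ and $\alpha\ge0$ we denote by $R_\alpha\mu$ the density of $\mu R_\alpha$, and we extend this notation by linearity. Then $R_\alpha\mu\to R\mu$ a.e. as $\alpha\downarrow0$, and for $\alpha>0$,
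\begin{equation}\label{res}
\alpha\|R_\alpha\mu\|_{L^1}\le\|\mu\|,\qquad \|R\mu\|_g\le\|\mu\|,\qquad
R\mu-R_\alpha\mu=\alpha R_\alpha R\mu=\alpha RR_\alpha\mu.
\end{equation}

\section{Weak and fine renormalized solutions}

We begin with bounded solutions.

\begin{lemma}\label{bdd}
For a bounded Borel function $w$ and $\sigma\in\MM_b$ the following are equivalent:
\begin{enumerate}
\item[\rm(a)] $\sigma$ is admissible and $w=R\sigma$ a.e.,
\item[\rm(b)] $w\in D_e(\EE)$ and $\EE(w,\eta)=\langle\sigma,\eta\rangle$ for all $\eta\in\CC$,
\item[\rm(c)] $w\in D_e(\EE)$, $\sigma\in\MM_{0,b}$ and $\EE(w,\eta)=\langle\sigma,\eta\rangle$ for all bounded $\eta\in D_e(\EE)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume (a). The function $w_\varepsilon=R_\varepsilon\sigma=w-\varepsilon R_\varepsilon w$ is integrable and bounded by $2\|w\|_\infty$. For bounded Borel $\eta$,
\[
\beta(w_\varepsilon-\beta R_{\beta+\varepsilon}w_\varepsilon,\eta)=\langle\sigma,\beta R_{\beta+\varepsilon}\eta\rangle .
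\]
The left-hand side is the approximating form of $\EE_\varepsilon=\EE+\varepsilon(\cdot,\cdot)$ (see \cite[Lemma 1.3.4]{FOT}). Let $\beta\to\infty$, first with $\eta=w_\varepsilon$ and then with $\eta\in\CC$. We get $w_\varepsilon\in D(\EE)$ and
\[
\EE_\varepsilon(w_\varepsilon,w_\varepsilon)\le2\|w\|_\infty\|\sigma\|,\qquad
\EE_\varepsilon(w_\varepsilon,\eta)=\langle\sigma,\eta\rangle,\quad\eta\in\CC.
\]
Letting $\varepsilon\downarrow0$ gives (b).

The passage from (b) to (c) is a classical argument. Let $K$ be a compact set of zero capacity and let $V\supset K$ be open. Choose $\chi,\eta_n\in\CC$ with $\one_K\le\chi\le\one_V$, $\eta_n\ge\one_K$ and $\EE_1(\eta_n,\eta_n)\to0$. Since $\eta_n\wedge\chi\to0$ weakly, (b) yields $|\sigma(K)|\le|\sigma|(V\setminus K)$. Hence $\sigma(K)=0$, and $\sigma$ is smooth by inner regularity. If $\eta\in D_e(\EE)$ and $|\eta|\le k$, take $\eta_n\in\CC$ converging to $\eta$ in norm and q.e., and pass to the limit in (b) tested with $T_k(\eta_n)$. This gives (c).

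Finally, (a) follows from (c) by Lemma \ref{adm} and (\ref{pot}), on taking $\eta=Rf$ with $0\le f\le g$.
\end{proof}

For a function $\psi\ge0$ put $T_\psi(u)=(u\wedge\psi)\vee(-\psi)$. A \emph{sequence of levels} for $u$ is a sequence $(\psi_n)$ of bounded excessive functions such that $T_{\psi_n}(u)\to u$ a.e. The basic example is $\psi_n=n$.

\begin{definition}
A Borel function $u$ is a \emph{weak renormalized solution} to (\ref{eq}) if (i)--(iii) hold with the family $T_k(u)$ replaced by $T_{\psi_n}(u)$ for some sequence of levels $(\psi_n)$. It is a \emph{fine renormalized solution} if (i), (ii) hold and $\nu_k\to\mu_c$ finely.
\end{definition}

Solutions which are equal a.e. are identified. Fine renormalized solutions are renormalized solutions, and these are weak renormalized solutions. Given a weak renormalized solution $u$, we put $u_n=T_{\psi_n}(u)$ and $\sigma_n=\mu_d+\nu_n$. By Lemma \ref{bdd},
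\begin{equation}\label{appr}
u_n=R\sigma_n\to u\ \mbox{ a.e.},\qquad |u_n|\le|u|,\qquad \sigma_n\to\mu\ \mbox{ narrowly}.
\end{equation}
By (\ref{res}) and Fatou's lemma $\|u\|_g<\infty$, so $\|u_n-u\|_g\to0$.

\begin{lemma}\label{conv}
Let $\gamma\ge0$ be admissible, and let $s_n$ be excessive functions such that $s_n\le R\gamma$ and $s_n\to R\gamma$ a.e. Then $s_n=R\gamma_n$ a.e., where $\gamma_n\ge0$ are admissible and $\gamma_n\to\gamma$ finely. If $s_n=R\gamma$ a.e. on a finely open Borel set $O_n$, then $\gamma_n\ge\one_{O_n}\cdot\gamma$.
\end{lemma}
\begin{proof}
Theorem \ref{rost} gives $s_n\cdot m=\gamma_nR$ with $\gamma_n=P_\gamma(X_{\tau_n}\in\cdot\,,\tau_n<\zeta)$. By the strong Markov property,
\begin{equation}\label{occ}
E_\gamma\int_0^{\tau_n}f(X_t)\,dt=(R\gamma-s_n,f),\quad 0\le f\le g.
\end{equation}
Since $\gamma R\ll m$, we have $P_\gamma$-a.s. that $g(X_t)>0$ for a.e. $t<\zeta$. Hence $Y_\delta=\int_0^\delta g(X_t)\,dt>0$ a.s. for each $\delta>0$. By (\ref{occ}), $E_\gamma[Y_\delta;\tau_n>\delta]\to0$, so $\tau_n\to0$ in $P_\gamma$-measure. For $\eta\in C^f_b(E)$ the process $\eta(X)$ is right continuous, and therefore
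\[
\langle\gamma_n,\eta\rangle=E_\gamma\eta(X_{\tau_n})\to\langle\gamma,\eta\rangle.
\]
Finally, (\ref{occ}) with $f=g\one_{O_n}$ shows that $\tau_n=0$ a.s. on $\{X_0\in O_n\}$.
\end{proof}

\begin{theorem}\label{fine}
Let $\mu\in\MM_b$.
\begin{enumerate}
\item[\rm(i)] If $\mu$ is admissible and $(\psi_n)$ is a sequence of levels for $R\mu$, then $T_{\psi_n}(R\mu)=R\sigma_n$, where $\sigma_n\in\MM_{0,b}$ and $\sigma_n\to\mu$ finely.
\item[\rm(ii)] A fine renormalized solution to {\rm(\ref{eq})} exists if and only if $\mu$ is admissible. It is then unique and equal to $R\mu$, and $\nu_k^\pm\to\mu_c^\pm$ finely.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\mu$ be admissible, let $u=R\mu$, and let $s_\pm$ be excessive versions of $R\mu^\pm$. The excessive functions
\[
s_{\pm,n}=s_\pm\wedge(s_\mp+\psi_n)
\]
are equal a.e. to $s_\pm-(\pm u-\psi_n)^+$. Hence $s_{\pm,n}\to s_\pm$ and $s_{+,n}-s_{-,n}=T_{\psi_n}(u)$ a.e. By Lemma \ref{conv}, $s_{\pm,n}=R\gamma_{\pm,n}$ with $\gamma_{\pm,n}\to\mu^\pm$ finely. The measure $\sigma_n=\gamma_{+,n}-\gamma_{-,n}$ is smooth by Lemma \ref{bdd}. This proves (i).

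Now take $\psi_n=k_n$, where $k_n\to\infty$ is an arbitrary sequence of positive numbers. By (i) and Lemma \ref{bdd}, $u$ is a fine renormalized solution, with $\nu_{k_n}=\sigma_n-\mu_d$. On the finely open set $O_{\pm,n}=\{s_\pm<k_n\}$ we have $s_{\pm,n}=s_\pm$, so
\[
\lambda_{\pm,n}:=\gamma_{\pm,n}-\one_{O_{\pm,n}}\cdot\mu_d^\pm\ge0.
\]
Since $s_\pm<\infty$ q.e., $|\mu_d|(E\setminus O_{\pm,n})\to0$. Consequently, $\lambda_{\pm,n}\to\mu_c^\pm$ finely and $\|\nu_{k_n}-\lambda_{+,n}+\lambda_{-,n}\|\to0$. The norm is narrowly lower semicontinuous, so
\[
2\|\lambda_{+,n}\wedge\lambda_{-,n}\|=\|\lambda_{+,n}\|+\|\lambda_{-,n}\|-\|\lambda_{+,n}-\lambda_{-,n}\|\to0.
\]
Thus $\|\nu_{k_n}^\pm-\lambda_{\pm,n}\|\to0$, and $\nu_k^\pm\to\mu_c^\pm$ finely.

Conversely, let $u$ be a fine renormalized solution for some $\mu\in\MM_b$. Then $\sigma_n\to\mu$ finely in (\ref{appr}), so $\mu$ is admissible by Lemma \ref{adm}. For $0\le f\le g$ we have $(u,f)=\lim\langle\sigma_n,Rf\rangle=\langle\mu,Rf\rangle$. Hence $u=R\mu$.
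\end{proof}

\section{Uniqueness for general measure data}\label{sec4}

\subsection{Operators with a Green function}

In this subsection we assume (G). Then $R$ is proper, and every excessive function is an increasing limit of potentials $Rf_j$ with $f_j\ge0$. An inequality between excessive functions which holds a.e. holds everywhere. For $\gamma\ge0$ we use the excessive version $R\gamma=\int G(\cdot,y)\,\gamma(dy)$.

For excessive $h,v$ put
\[
L(h,v)=\sup\{(h,f):f\ge0,\ Rf\le v\},\qquad M(h)=L(h,1).
\]
This is the energy functional of $h\cdot m$ (see \cite{Getoor}), and we call $M(h)$ the \emph{mass} of $h$. Clearly $\|h\|_g\le M(h)$ and $L(R\gamma,v)=\langle\gamma,v\rangle$. Moreover, $L$ is increasing in $h$, and by Fatou's lemma,
\begin{equation}\label{lsc}
L(h,v)\le\liminf_n L(h_n,v)\quad\mbox{if }h\le\liminf_n h_n\mbox{ a.e.}
\end{equation}

For open $V\subset E$ let $S_V=\inf\{t>0:X_t\in V\}$ and $H_Vf(x)=E_xf(X_{S_V})$. An excessive function $h$ has a \emph{pole} at $x$ if $H_Vh=h$ for every open $V\ni x$. Hunt's switching identity \cite[Section VI.1]{BG} states that
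\begin{equation}\label{sw}
H_VR\gamma=R(\gamma H_V).
\end{equation}
The measure $\gamma H_V$ is carried by $\overline V$, and it equals $\gamma$ if $\gamma$ is carried by $V$.

We shall use the saturation of the state space; see \cite[Chapter 1]{BB}, and also \cite{BBR,BCR}.

\begin{theorem}\label{sat}
There is a Borel right process $\BX^*$ with proper potential kernel $R^*$, on a Lusin space $E^*$ containing $E$ as a measurable subspace, with the following properties.
\begin{enumerate}
\item[\rm(i)] The set $N=E^*\setminus E$ is polar for $\BX^*$, and $\BX^*$ started in $E$ is a copy of $\BX$.
\item[\rm(ii)] If $h$ is excessive and $M(h)<\infty$, then $h\cdot m=\gamma R^*$ for a finite positive measure $\gamma$ on $E^*$.
\end{enumerate}
\end{theorem}

Let $\gamma$ be a finite positive measure on $E^*$. The measures $\gamma_j=j\gamma R_j^*$ are carried by $E$, and $\gamma_jR\uparrow\gamma R^*$. Hence $\gamma R^*$ has the excessive density $R\gamma:=\lim R\gamma_j$, and $M(R\gamma)=\lim\|\gamma_j\|=\|\gamma\|$. For $f\ge0$ the function $H_V^*R^*f$ is excessive on $E^*$, so by (\ref{sw}),
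\[
(H_VR\gamma,f)=\lim_j\langle\gamma_j,H_VRf\rangle=\langle\gamma,H_V^*R^*f\rangle.
\]
Thus
\begin{equation}\label{sw2}
H_VR\gamma=R(\gamma H^*_V).
\end{equation}

The cut-off condition mentioned in the introduction is the following:
\begin{enumerate}
\item[(C)] for every $x\in E$ and every open $V\ni x$ there is a difference $\varphi$ of two bounded excessive functions such that $\varphi\le\one_V$ and $\varphi=1$ near $x$.
\end{enumerate}
It holds, for instance, if $E\subset\BR^d$ is open, $C_c^\infty(E)\subset D(A)$, and $R|A\varphi|$ is bounded for each $\varphi\in C_c^\infty(E)$.

\begin{lemma}\label{pole}
Let $h$ be excessive with a pole at $x$ and $M(h)=1$. There are bounded potentials $\psi_n=R\rho_n\le h$ such that $\psi_n\to h$ a.e., $\|\rho_n\|\to1$, and $\rho_n\ge0$ is carried by the closed ball of radius $1/n$ about $x$. In particular, $h$ is a weak renormalized solution for $\mu=\delta_x$. Under {\rm(C)} it is a renormalized solution.
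\end{lemma}
\begin{proof}
Fix $k>0$ and let $Rf_j\uparrow h\wedge k$. Then $\|f_j\|_{L^1}=M(Rf_j)\le1$ and $(f_j,Rf_j)\le k$. By (\ref{pot}), $Rf_j\to h\wedge k$ weakly in $D_e(\EE)$. So $h\wedge k$ satisfies Lemma \ref{bdd}(b) with a vague limit point $\sigma_k$ of $(f_j\cdot m)$. Thus $h\wedge k=R\sigma_k$, where $\sigma_k\ge0$ is smooth and $\|\sigma_k\|\le1$.

Let $V_n$ be the open ball of radius $1/n$ about $x$. As $k\to\infty$ we have $H_{V_n}(h\wedge k)\uparrow H_{V_n}h=h$. Choose $k_n$ so that $\psi_n=H_{V_n}(h\wedge k_n)$ satisfies $\|h-\psi_n\|_g\le2^{-n}$. By (\ref{sw}), $\psi_n=R\rho_n$ with $\rho_n$ carried by $\overline{V}_n$. By (\ref{lsc}) and the monotonicity of $L$, for every bounded excessive $v$,
\begin{equation}\label{same}
\lim_n\langle\rho_n,v\rangle=L(h,v)=\lim_k\langle\sigma_k,v\rangle .
\end{equation}
Taking $v=1$ gives $\|\rho_n\|\to1$, so $\rho_n\to\delta_x$ narrowly. Since $T_{\psi_n}(h)=\psi_n$, Lemma \ref{bdd} shows that $h$ is a weak renormalized solution.

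If $V$ and $\varphi$ are as in (C), then (\ref{same}) gives
\[
\liminf_k\sigma_k(V)\ge\lim_k\langle\sigma_k,\varphi\rangle=\lim_n\langle\rho_n,\varphi\rangle=1.
\]
Hence $\sigma_k\to\delta_x$ narrowly.
\end{proof}

\begin{theorem}\label{main}
Assume {\rm(G)}. The following are equivalent:
\begin{enumerate}
\item[\rm(a)] condition {\rm(P)} holds,
\item[\rm(b)] for every $\mu\in\MM_b$, $R\mu$ is the only weak renormalized solution to {\rm(\ref{eq})},
\item[\rm(c)] for every $x\in E$, $G(\cdot,x)$ is the only nonnegative weak renormalized solution to $-Au=\delta_x$.
\end{enumerate}
In particular, under {\rm(P)} equation {\rm(\ref{eq})} has exactly one renormalized solution for every $\mu\in\MM_b$. If {\rm(C)} holds, the equivalence remains true with the word ``weak'' deleted.
\end{theorem}
\begin{proof}
By Theorem \ref{fine}, $R\mu$ is a renormalized solution. Clearly (b) implies (c), and (c) implies (a) by Lemma \ref{pole}. Under (C) these two implications also hold without the word ``weak''. It remains to prove that (a) implies (b). Assume (P), and let $u$ be a weak renormalized solution, with $u_n,\sigma_n$ as in (\ref{appr}).

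\emph{Step 1.} Let $V\subset E$ be open and relatively compact. We claim that no $z\in N$ is regular for $V$. Suppose that some $z\in N$ is. By compactness of $\overline V$ and Blumenthal's zero-one law, there is $x\in\overline V$ such that $z$ is regular for every neighbourhood $W$ of $x$. Then $\delta_zH_W^*=\delta_z$, so $R\delta_z$ has a pole at $x$ by (\ref{sw2}). Its mass is one, so (P) gives $\delta_zR^*=\delta_xR^*$. This contradicts Theorem \ref{rost}(i) and proves the claim. Since $N$ is polar, it follows that $\gamma H_V^*$ is carried by $E$ for every finite measure $\gamma$ on $E^*$.

\emph{Step 2.} Let $s_\pm$ be the excessive version of $\liminf_nR\sigma_n^\pm$. These functions have finite mass by (\ref{lsc}). Since $R\sigma_n^+-R\sigma_n^-\to u$, we have $s_+=u+s_-$ a.e. By Theorem \ref{sat}, $u=R\beta^+-R\beta^-$ a.e. for a bounded signed measure $\beta$ on $E^*$. Put $s=R|\beta|$. Then $|u_n|\le|u|\le s$ a.e., and therefore
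\begin{equation}\label{dom}
R\sigma_n^+\le R\sigma_n^-+s\quad\mbox{on }E.
\end{equation}

\emph{Step 3.} We show that $|\beta|(N)=0$. Let $\varepsilon>0$. By tightness there is a relatively compact open set $V$ such that $\theta_n=\one_{E\setminus V}\cdot|\sigma_n|$ satisfies $\|\theta_n\|\le\varepsilon$ for all $n$. The kernel $H_V$ leaves $R(\one_V\cdot\sigma_n^+)$ unchanged, so by (\ref{dom}),
\[
R\sigma_n^+\le H_VR\sigma_n^++R\theta_n\le R\sigma_n^-+H_Vs+R\theta_n .
\]
Hence $u\le H_Vs+\liminf_nR\theta_n$ a.e. By Step 1 and (\ref{sw2}), $H_Vs=R\rho$ with $\rho(N)=0$. By (\ref{lsc}) and Theorem \ref{sat}, $\liminf_nR\theta_n=R\theta$ a.e. for a positive measure $\theta$ on $E^*$ with $\|\theta\|\le\varepsilon$. Thus
\[
\beta^+R^*\le(\beta^-+\rho+\theta)R^*.
\]
By both parts of Theorem \ref{rost}, $\beta^+$ is the distribution of $X^*_\tau$, for some randomized stopping time $\tau$, when the initial measure is $\beta^-+\rho+\theta$. As $N$ is polar, $X_\tau^*\in N$ only if $\tau=0$. Therefore $\beta^+\le\beta^-+\theta$ on $N$. Since $\beta^+\perp\beta^-$, we get $\beta^+(N)\le\varepsilon$. Hence $\beta^+(N)=0$. The same argument for $-u$ gives $\beta^-(N)=0$.

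\emph{Step 4.} We now have $u=R\beta$ with $\beta\in\MM_b$. By Lemma \ref{bdd}, $\sigma_n$ is determined by $u_n$, so Theorem \ref{fine}(i) yields $\sigma_n\to\beta$ finely. Comparing with (\ref{appr}) gives $\beta=\mu$.
\end{proof}

The next corollary includes the strong Feller case of \cite{K}.

\begin{corollary}
Assume {\rm(G)}, and suppose that for every $x\in E$ there is $c_x\ge1$ such that
\[
\limsup_{y\to x}Rf(y)\le c_xRf(x),\quad 0\le f\le g.
\]
Then {\rm(P)} holds. In particular, {\rm(P)} holds if $R_1f$ is upper semicontinuous for all bounded Borel $f\ge0$.
\end{corollary}
\begin{proof}
Let $h$ and $\rho_n$ be as in Lemma \ref{pole}. For $0\le f\le g$ we have $(h,f)=\lim\langle\rho_n,Rf\rangle\le c_xRf(x)$, so $h\le c_xR\delta_x$. By Theorem \ref{rost}, $h=R\gamma$ for a finite measure $\gamma$ on $E$. By Lemma \ref{conv}, $\rho_n\to\gamma$, whence $\gamma=\delta_x$. For the last assertion note that $Rf=R_1(f+Rf)$.
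\end{proof}

\subsection{Feller operators}

Here (G) is no longer assumed.

\begin{theorem}\label{feller}
Assume {\rm(F)} and let $\mu\in\MM_b$.
\begin{enumerate}
\item[\rm(i)] Equation {\rm(\ref{eq})} has a renormalized solution in $L^1_{loc}(E;m)$ if and only if $\mu$ is admissible and $R\mu\in L^1_{loc}(E;m)$. Every weak renormalized solution in $L^1_{loc}(E;m)$ equals $R\mu$.
\item[\rm(ii)] If $R\one_K$ is bounded for each compact $K$, then {\rm(\ref{eq})} has at most one renormalized solution, and it has one if and only if $\mu$ is admissible.
\end{enumerate}
\end{theorem}
\begin{proof}
Existence follows from Theorem \ref{fine}. Under the hypothesis of (ii) every solution is locally integrable, because $(|u|,\one_K)\le\liminf\langle|\sigma_n|,R\one_K\rangle$. So it suffices to show that if (\ref{appr}) holds and $u\in L^1_{loc}$, then $\mu$ is admissible and $u=R\mu$.

\emph{Step 1.} Fix $\alpha>0$, and put $v=R_\varepsilon\sigma_n\in L^1$ and $Q=\alpha R_{\alpha+\varepsilon}$. Since $\int Q|v|\,dm\le\int|v|\,dm$ and $v-Qv=R_{\alpha+\varepsilon}\sigma_n$,
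\[
\int(Q|v|-|v|)^+dm\le\int(|v|-Q|v|)^+dm\le\|v-Qv\|_{L^1}\le\|\sigma_n\|/\alpha.
\]
Thus $(|v|,Q\one_K)\le(|v|,\one_K)+\|\sigma_n\|/\alpha$ for compact $K$. As $\varepsilon\downarrow0$, $v\to u_n$ boundedly a.e. Letting $\varepsilon\downarrow0$ and then $n\to\infty$, we get by Fatou's lemma
\[
(\alpha R_\alpha|u|,\one_K)\le(|u|,\one_K)+\sup_n\|\sigma_n\|/\alpha<\infty .
\]

\emph{Step 2.} By Step 1 and dominated convergence, $R_\alpha\sigma_n=u_n-\alpha R_\alpha u_n$ converges in $L^1_{loc}$ to $u-\alpha R_\alpha u$. By (F), for $f\in C_c(E)$,
\[
(R_\alpha\sigma_n,f)=\langle\sigma_n,R_\alpha f\rangle\to\langle\mu,R_\alpha f\rangle.
\]
Hence $\mu R_\alpha=(u-\alpha R_\alpha u)\cdot m$. So $\mu$ is admissible, and $\theta_n=\sigma_n-\mu$ satisfies $R_\alpha\theta_n\to0$ in $L^1_{loc}$ for each $\alpha>0$.

\emph{Step 3.} Let $\varepsilon>0$. Choose a compact set $K$ with $\sup_n|\theta_n|(E\setminus K)\le\varepsilon$, and $\chi\in C_c(E)$ with $\one_K\le\chi\le1$. The continuous functions $jR_j\chi$, $j\ge1$, converge to $1$ boundedly and pointwise on $K$, hence weakly in $C(K)$. By Mazur's lemma some finite convex combination $\varphi=\sum_jc_j\,jR_j\chi$ satisfies $\varphi\ge1-\varepsilon$ on $K$. Therefore
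\[
\sum_jc_j\,j\int_{\{\chi=0\}}|R_j\theta_n|\,dm\le\langle|\theta_n|,1-\varphi\rangle\le\varepsilon(\|\theta_n\|+1).
\]
By (\ref{res}), $\|R\theta_n\|_g\le2j\|R_j\theta_n\|_{L^1}$ for every $j\ge1$. Averaging with the weights $c_j$ and using Step 2 on the support of $\chi$, we obtain
\[
\|u-R\mu\|_g=\lim_n\|R\theta_n\|_g\le2\varepsilon(\sup_n\|\theta_n\|+1).
\]
Since $\varepsilon$ is arbitrary, $u=R\mu$.
\end{proof}

\begin{example}
Theorem \ref{feller}(ii) applies to every transient symmetric L\'evy process on $\BR^d$, whether or not it has a Green function. The renormalized solution is unique, and it exists if and only if $\mu*R_1(0,\cdot)$ is absolutely continuous.
\end{example}

As in \cite{K}, a renormalized solution to $-Au=f(\cdot,u)+\mu$ is a function $u$ such that $f(\cdot,u)\in L^1(E;m)$ and (i)--(iii) hold with the datum $f(\cdot,u)\cdot m+\mu$.

\begin{corollary}
Let $f$ be nonincreasing in the second variable. Under {\rm(G)} and {\rm(P)}, the equation $-Au=f(\cdot,u)+\mu$ has at most one renormalized solution. Under {\rm(F)} it has at most one in $L^1_{loc}(E;m)$.
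\end{corollary}
\begin{proof}
By Theorem \ref{main} or Theorem \ref{feller}, two solutions satisfy $u_1-u_2=Rq$, where $q=f(\cdot,u_1)-f(\cdot,u_2)$ and $qRq\le0$ a.e. After changing $q$ on a null set, we have $Rq^+\le Rq^-$ on $\{q>0\}$. By the domination principle this inequality holds everywhere, so $u_1\le u_2$. By symmetry $u_1=u_2$.
\end{proof}

\section{Sharpness of the assumptions}

\begin{example}\label{ex1}
Let $E=(-1,1)$ with the Lebesgue measure, let $l\in\{1,2\}$, and let $\EE$ be the closure of the form $\int|x|^lu'v'\,dx$ on $C_c^\infty(E)$. It is regular and transient, and $\{0\}$ has zero capacity. Put
\[
h_+(x)=\int_x^1t^{-l}\,dt\ \ (x>0),\qquad h_+(x)=0\ \ (x\le0),\qquad h_-(x)=h_+(-x),
\]
and define $x_k>0$ by $h_+(x_k)=k$. For $n\ge k$ the Lipschitz function $w_n=(h_+\wedge k)\min\{1,(2-h_+/n)^+\}$ has energy $k+k^2/n$, and
\[
\EE(w_n,\eta)=\eta(x_k)+\tfrac kn(\eta(x_n)-\eta(x_{2n})),\quad\eta\in\CC.
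\]
Letting $n\to\infty$ and using Lemma \ref{bdd}, we see that $h_+$ satisfies (i)--(iii) with $\nu_k=\delta_{x_k}\to\delta_0$. Thus $h_+$ and $h_-$ are distinct nonnegative renormalized solutions to $-(|x|^lu')'=\delta_0$.

For $l=1$ an associated Hunt process is $\pm|B_t|^2/2$, killed on leaving $E$. Here $B$ is a planar Brownian motion, and the sign is $+$ exactly when the starting point is nonnegative. So (G) holds, and $h_\pm\in L^p$ for all $p<\infty$.

For $l=2$ an associated Hunt process is $x\exp(\sqrt2W_t+t)$, killed on leaving $E$, where $W$ is a linear Brownian motion. Its resolvent preserves $C_b(E)$, and $h_\pm\le1/|x|$. So $L^1_{loc}$ cannot be replaced by weak $L^1$ in Theorem \ref{feller}.
\end{example}

\begin{example}\label{ex2}
We now combine (G) with the Feller property. Let $\BN\cup\{\infty\}$ be the one-point compactification of $\BN=\{1,2,\dots\}$, and let
\[
E=\{(n,j):n\in\BN\cup\{\infty\},\ j\in\BN\cup\{0\},\ j\le n\}
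\]
with the product topology. Put $a_n=2^{-n}$, $a_\infty=1$ and $m(\{(n,j)\})=a_n2^j$. This is a Radon measure. With the convention $u(0,0)=0$, define
\[
\EE(u,u)=\sum_{n\le\infty}\sum_{j<n}a_n2^j\big(u(n,j+1)-u(n,j)\big)^2
+\sum_{n<\infty}4^{-n}\big(u(n,0)-u(n-1,0)\big)^2 .
\]
The associated chain moves from $(n,j)$ to $(n,j+1)$ at rate $1$ and to $(n,j-1)$ at rate $1/2$, whenever these points are in $E$. For finite $n$ it also moves from $(n,0)$ to $(n\pm1,0)$ at rates at most $2^{-n}$, and a jump to $(0,0)$ means killing.

The rates are bounded, so $\EE$ is bounded on $L^2(E;m)$ and hence regular. It is transient, because the chain drifts to infinity on $\{n=\infty\}$ and is irreducible with killing on $\{n<\infty\}$. Every point has positive measure, so (G) holds. The rates at $(n,j)$ converge to those at $(\infty,j)$, so $A$ is a bounded operator on $C_b(E)$. Therefore both the semigroup and the resolvent preserve $C_b(E)$.

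Let $h_n=4+\dots+4^n$, and put $h(n,j)=h_n$ for finite $n$ and $h(\infty,j)=0$. Let $k=(1-t)h_n+th_{n+1}$ with $t\in[0,1]$. Here we allow $n=0$, with $h_0=0$. For $i>n$ the finitely supported function $w_i$, equal to $T_k(h)$ where the first coordinate is at most $i$ and to zero elsewhere, has energy at most $k+k^24^{-i-1}$. A telescoping sum gives
\[
\EE(w_i,\eta)=(1-t)\eta(n,0)+t\eta(n+1,0)+O(4^{-i}),\quad\eta\in\CC.
\]
Letting $i\to\infty$ and using Lemma \ref{bdd}, we get $T_k(h)=R\sigma_k$, where
\[
\sigma_k=(1-t)\delta_{(n,0)}+t\delta_{(n+1,0)}\to\delta_{(\infty,0)}\quad\mbox{narrowly as }k\to\infty.
\]
Hence $h$ is a renormalized solution for $\mu=\delta_{(\infty,0)}$. It differs from the solution $R\mu$, which vanishes on $\{n<\infty\}$.
\end{example}

\begin{example}\label{ex3}
Condition (C) cannot be omitted from the last assertion of Theorem \ref{main}. Let $E=\BN\cup\{a,b\}$, where the odd integers converge to $a$ and the even integers to $b$. Put $m(\{n\})=2^{-n}$, $m(\{a\})=m(\{b\})=1$ and, with $u(0)=0$,
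\[
\EE(u,u)=\sum_{n\ge1}4^{-n}(u(n)-u(n-1))^2+u(a)^2+u(b)^2.
\]
This form is regular and transient, and (G) holds. Let $h(n)=h_n$ as in Example \ref{ex2}, and $h(a)=h(b)=0$. Then $T_{h_n}(h)=R\delta_n$. Using the levels $h_{2n+1}$, we see that $h\ne R\delta_a$ is a weak renormalized solution for $\delta_a$. So (P) fails.

Nevertheless, renormalized solutions are unique. Let $u$ be one, and put $F_n=4^{-n}(u(n)-u(n-1))$. Testing with $\one_{\{n\}}$ gives $F_n-F_{n+1}=\mu(\{n\})$. Hence $F_n$ has a limit $c$, and $u=R\beta+ch$ with $\beta=\one_\BN\cdot\mu+u(a)\delta_a+u(b)\delta_b$. Suppose that $c\ne0$. Then $|u(n)|$ eventually increases to infinity, and for large $n$ and $k=|u(n)|$,
\[
\mu_d+\nu_k=\one_{\{1,\dots,n-1,a,b\}}\cdot\beta+F_n\delta_n.
\]
These measures have no narrow limit. So $c=0$, and $\beta=\mu$ by Theorem \ref{fine}(i).
\end{example}

\section{Renormalized solutions for Leray--Lions operators}\label{sec6}

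Let $\Omega$ be the unit ball in $\BR^d$, $d\ge2$, let $S$ be its boundary, and let $1<p<d$. We consider the problem
\begin{equation}\label{nl}
-\mbox{div}\,a(x,\nabla u)=\mu\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }S.
\end{equation}
Write $a=a(x,\xi)$ and $a'=a(x,\xi')$ for $\xi\ne\xi'$. The existence theory of \cite{DMOP} covers Carath\'eodory fields such that
\begin{equation}\label{ll}
a\cdot\xi\ge c|\xi|^p,\qquad |a|\le C|\xi|^{p-1},\qquad (a-a')\cdot(\xi-\xi')>0.
\end{equation}
The partial uniqueness theorems of \cite{DMOP,Guibe} apply if, in addition, for $p\ge2$,
\begin{equation}\label{big}
(a-a')\cdot(\xi-\xi')\ge c|\xi-\xi'|^p,\qquad |a-a'|\le C(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|,
\end{equation}
and for $p<2$,
\begin{equation}\label{small}
(a-a')\cdot(\xi-\xi')\ge c(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\qquad |a-a'|\le C|\xi-\xi'|^{p-1}.
\end{equation}

We need the definition of \cite{DMOP} only for $u\ge0$ and concentrated $\mu\ge0$. It requires that $T_k(u)\in W_0^{1,p}(\Omega)$, that $|\nabla u|^{p-1}\in L^s(\Omega)$ for $s<d/(d-1)$, and that
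\begin{equation}\label{nldef}
\int_\Omega a(x,\nabla T_k(u))\cdot\nabla\eta\,dx=\langle\nu_k,\eta\rangle,\quad\eta\in W^{1,p}_0(\Omega)\cap L^\infty(\Omega).
\end{equation}
Here $\nu_k\ge0$ must be carried by $\{u=k\}$, charge no set of zero $p$-capacity, and converge narrowly to $\mu$.

\begin{lemma}\label{field}
Let $q\ge2$, $\Lambda\ge1$ and $\varepsilon>0$, with $\varepsilon\le q-2$ if $q>2$. There are $\delta,c_0>0$ with the following property. For every unit vector $e$, every $\kappa\in[0,1]$ and every symmetric matrix $B$ with $(\kappa/\Lambda)I\le B\le\Lambda I$, there is a homeomorphism $b$ of $\BR^d$ which satisfies {\rm(\ref{ll})} with exponent $q$ and
\begin{equation}\label{lin}
b(e+z)=e+\delta Bz\quad\mbox{whenever }|z|^\varepsilon\le c_0\kappa.
\end{equation}
If $q>2$, then $b$ satisfies {\rm(\ref{big})} with exponent $q$, and $b^{-1}$ satisfies {\rm(\ref{ll})} and {\rm(\ref{small})} with exponent $q/(q-1)$. The constants do not depend on $(e,\kappa,B)$, and $b$ depends continuously on these parameters.
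\end{lemma}
\begin{proof}
Let $\Phi(\xi)=|\xi|^q/q-e\cdot\xi+1-1/q$ and $U=\{|\xi-e|<1/2\}$. The function $\Phi$ is strictly convex. On $U$ its Hessian is comparable to $I$, and both $\Phi$ and $|\nabla\Phi|^2$ are comparable to $|\xi-e|^2$. Choose $s_0>0$ with $\{\Phi\le2s_0\}\subset U$, and a smooth function $Z$ equal to $1$ on $[0,s_0]$ and to $0$ on $[2s_0,\infty)$. Put $\vartheta(s)=\min\{1,(2(s/s_0)^{\varepsilon/2}-\kappa)^+\}$ and
\[
b(\xi)=e+\vartheta(\Phi)\nabla\Phi+\tfrac\delta2\nabla\big[Z(\Phi)\,B(\xi-e)\cdot(\xi-e)\big].
\]
If $c_0$ is small and $|z|^\varepsilon\le c_0\kappa$, then $\Phi<s_0$ and $\vartheta(\Phi)=0$ at $e+z$. This gives (\ref{lin}).

On $\{\Phi\ge2s_0\}$ we have $b(\xi)=|\xi|^{q-2}\xi$. On $\{s_0\le\Phi\le2s_0\}$ we have $\nabla b=\nabla^2\Phi+O(\delta)$. On $\{\Phi<s_0\}$,
\[
\nabla b=\vartheta(\Phi)\nabla^2\Phi+\vartheta'(\Phi)\nabla\Phi\otimes\nabla\Phi+\delta B,
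\]
apart from finitely many level sets of $\Phi$, each of which meets a line in at most two points. Here $0\le\Phi\vartheta'(\Phi)\le\varepsilon$ and $\vartheta(\Phi)+\kappa\ge(\Phi/s_0)^{\varepsilon/2}$. Hence, for a small fixed $\delta$, the map $b$ is locally Lipschitz, $\nabla b$ is symmetric, and
\[
c|\xi-e|^\varepsilon I\le\nabla b\le CI\quad\mbox{on }U.
\]
Moreover, on $U$,
\[
b\cdot\xi\ge(1-\vartheta(\Phi))\,e\cdot\xi+\vartheta(\Phi)|\xi|^q-C\delta\ge2^{-q-1}.
\]

We have $b(\xi)-b(\xi')=J(\xi-\xi')$, where $J$ is the average of $\nabla b$ over the segment $[\xi',\xi]$. The matrix $J$ is symmetric and positive definite, and $\|J\|\le C(|\xi|+|\xi'|)^{q-2}$. So (\ref{ll}) holds, and $b$ is a homeomorphism because it is continuous, strictly monotone and coercive.

Let $q>2$. Then $\nabla b(\xi)\ge c\min\{|\xi|,|\xi-e|\}^{q-2}I$. At least half of the segment lies at distance at least $|\xi-\xi'|/8$ from both $0$ and $e$. Hence $J\ge c|\xi-\xi'|^{q-2}I$, which proves (\ref{big}). The assertions on $b^{-1}$ follow because $|b(\xi)|$ is comparable to $|\xi|^{q-1}$, $|b(\xi)-b(\xi')|\ge c|\xi-\xi'|^{q-1}$, and
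\[
(b(\xi)-b(\xi'))\cdot(\xi-\xi')\ge\|J\|^{-1}|b(\xi)-b(\xi')|^2. \qedhere
\]
\end{proof}

\begin{theorem}
For every $1<p<d$ there is a Carath\'eodory field $a$ satisfying {\rm(\ref{ll})} such that problem {\rm(\ref{nl})} with $\mu=|S|\delta_0$ has a continuum of positive renormalized solutions. The field satisfies {\rm(\ref{big})} if $p>2$ and {\rm(\ref{small})} if $p<2$.
\end{theorem}
\begin{proof}
Let $q=\max\{p,p/(p-1)\}$. Choose an odd integer $n\ge3$ such that $\varepsilon=4/(n-2)$ satisfies $\varepsilon\le q-2$ if $q>2$. For $x\in\Omega\setminus\{0\}$ put
\[
r=|x|,\quad e=-x/r,\quad t=x_1/r,\quad \varrho(r)=r^{-\frac{d-1}{p-1}},\quad \phi(r)=\int_r^1\varrho(s)\,ds,
\]
and define
\[
u_\lambda(x)=\phi(r)(1+\lambda t^n),\quad|\lambda|<1.
\]
The vector $y=n\phi\nabla t/\varrho$ is orthogonal to $e$. It is bounded, because $|\nabla t|\le1/r$ and $\phi\le Cr\varrho$ for $p<d$. We have
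\begin{equation}\label{grad}
\nabla u_\lambda/\varrho=e+\lambda t^{n-1}(te+y).
\end{equation}

Write $\xi=\xi_ee+\xi^\perp$ with $\xi^\perp\cdot e=0$, and define a symmetric matrix $B=B(x)$ by
\[
B\xi\cdot\xi=\begin{cases}t^2\xi_e^2+|t\xi^\perp-\xi_ey|^2,&p\ge2,\\
(t\xi_e+y\cdot\xi^\perp)^2+|\xi^\perp|^2,&p<2.\end{cases}
\]
Since $y$ is bounded and $|t|\le1$, in both cases $(t^4/\Lambda)I\le B\le\Lambda I$ with $\Lambda$ independent of $x$. Furthermore, $B(te+y)=t^3e$ if $p\ge2$, and $Be=t(te+y)$ if $p<2$. Let $b_x$ be given by Lemma \ref{field} with $\kappa=t^4$, and put
\[
a(x,\xi)=\begin{cases}\varrho^{p-1}b_x(\xi/\varrho),&p\ge2,\\ \varrho^{p-1}b_x^{-1}(\xi/\varrho),&p<2.\end{cases}
\]
Conditions (\ref{ll})--(\ref{small}) are invariant under this scaling, so $a$ has the asserted properties.

Let $|\lambda|$ be small. Then (\ref{lin}) applies, for all $x$, to $z=\lambda t^{n-1}(te+y)$ if $p\ge2$ and to $z=\delta^{-1}\lambda t^{n-2}e$ if $p<2$. Together with (\ref{grad}) it gives
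\[
a(x,\nabla u_\lambda)=r^{1-d}\,\omega_\lambda(t)\,e,\qquad
\omega_\lambda(t)=\begin{cases}1+\delta\lambda t^{n+2},&p\ge2,\\ 1+\delta^{-1}\lambda t^{n-2},&p<2.\end{cases}
\]
The function $\omega_\lambda$ is positive, and $\int_S\omega_\lambda(\theta_1)\,d\theta=|S|$ because $n$ is odd.

The truncation $T_k(u_\lambda)$ is Lipschitz and vanishes on $S$, and $|\nabla u_\lambda|^{p-1}\le Cr^{1-d}$. Along the ray with direction $\theta\in S$, the function $u_\lambda$ decreases from $\infty$ to $0$ and equals $k$ at a single radius $r_k(\theta)$. Integration in polar coordinates gives (\ref{nldef}) with
\[
\langle\nu_k,\eta\rangle=\int_S\omega_\lambda(\theta_1)\,\eta(r_k(\theta)\theta)\,d\theta .
\]
This positive measure has a bounded density on the smooth hypersurface $\{u_\lambda=k\}$, so it charges no set of zero $p$-capacity. Since $r_k\to0$ uniformly, $\nu_k\to|S|\delta_0$ narrowly. Thus $u_\lambda$ is a renormalized solution for every small $|\lambda|$.
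\end{proof}

\end{document}
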